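\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Maximal Betti Numbers and the Curvature Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $n$-manifold with almost nonnegative curvature operator satisfies $b_p\le\binom np$. We show that if equality holds in a single degree $0<p<n$, then the manifold is diffeomorphic to a torus.
\end{abstract}
\maketitle

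\section{Introduction}

We prove a stable version of the classical fact below. Write $\Rm$ for the curvature operator and $b_p$ for the real Betti numbers.

\begin{lemma}\label{lemma1}
Let $M$ be a connected closed Riemannian $n$-manifold with $\Rm\ge0$. If $b_p(M)=\binom np$ for some $0<p<n$, then $M$ is a flat torus.
\end{lemma}

\begin{proof}
Harmonic forms are parallel \cite{GM}, so the holonomy group acts trivially on $\Lambda^p\R^n$. It preserves every $p$-plane, hence every line, and so lies in $\{\pm1\}$. Thus $M$ is flat. An isometry of $\R^n$ with linear part $-1$ has a fixed point, so all deck transformations are translations.
\end{proof}

Gallot, building on work of Li, showed that the inequality $b_p\le\binom np$ persists when $\Rm\cdot\diam^2\ge-\epsilon(n)$; see \cite{Li,Gallot,Berard}. Peng, Wang and Wang recently recorded Lemma \ref{lemma1} and went on to raise the almost nonnegative case \cite[Theorem 6.4 and Conjecture 6.5]{PWW}.

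\begin{question}\label{ques1}
Is the torus the only manifold for which Gallot's inequality is an equality in some degree $0<p<n$?
\end{question}

The answer is yes. No upper curvature bound or lower volume bound is needed.

\begin{proposition}\label{prop1}
For each $n$ there is an $\epsilon(n)>0$ with the following property. Let $M$ be a connected closed Riemannian $n$-manifold with $\Rm\cdot\diam(M)^2\ge-\epsilon(n)$.\\
1. If $b_p(M)=\binom np$ for some $0<p<n$, then $M$ is diffeomorphic to $T^n$.\\
2. If $n\ge3$, then $\chi(M)<2^{n-1}$.
\end{proposition}

A Ricci curvature bound would not suffice, since $\#_3(S^2\times S^2)$ has $b_2=6$ and carries positive Ricci curvature \cite{SY}.

The difficult case is when $n$ and $p$ are both even. The flat orbifold $T^n/\{\pm1\}$ then has $b_p=\binom np$, and the Bochner formula cannot tell it from a manifold. We must show that its singular points cannot be smoothed with almost nonnegative curvature operator, even while the orbifold collapses. For this we prove two local results.

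\begin{definition}
A sequence $(M_i,p_i)$ of pointed connected Riemannian $n$-manifolds is admissible if there are $\epsilon_i\to0$ and $R_i\to\infty$ such that $\Rm(M_i)\ge-\epsilon_i$ and the closed ball of radius $R_i$ around $p_i$ is compact.
\end{definition}

An admissible sequence subconverges to a complete Alexandrov space of nonnegative curvature. The first result removes a Euclidean factor from the limit.

\begin{proposition}\label{prop2}
Let $(M_i,p_i)$ be an admissible sequence converging to $(\R^k\times Y,(0,y))$. For large $i$ there are submanifolds $N_i\ni p_i$ of codimension $k$, and metrics $h_i$ on them, with the following properties.\\
1. The sequence $(N_i,h_i,p_i)$ is admissible and converges to $(Y,y)$. In particular, if $Y$ is a point then $N_i$ is closed and its diameter tends to zero.\\
2. For each $R>0$ and large $i$, there are open embeddings
\[
\Phi_i:B^k(R)\times B_{N_i}(p_i,R)\to M_i
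\]
converging to the inclusion of $B^k(R)\times B_Y(y,R)$ in $\R^k\times Y$. Any sequence $z_i\in M_i$ converging to a point of this set eventually lies in the image of $\Phi_i$.
\end{proposition}

The metric $h_i$ is close to the induced metric, but is in general different from it. The second result bounds the codimension-two homology that can be hidden near one point of the limit.

\begin{proposition}\label{prop3}
Let $(M_i,p_i)$ be an admissible sequence of $n$-manifolds converging to $(X,p)$, with $\dim(X)\ge2$. For each $R>0$ there is an $r\in(0,R)$ such that, for large $i$, the map
\begin{equation}\label{inclusion}
H_{n-2}(B(p_i,r);\Z_2)\to H_{n-2}(B(p_i,R);\Z_2)
\end{equation}
has rank at most one. If $\dim(X)\ge3$, then $r$ can be chosen so that the map is zero.
\end{proposition}

The closest earlier results known to us are the following.\\
1. For $p=1$, Proposition \ref{prop1}.1 is due to Yamaguchi, who needs only almost nonnegative sectional curvature \cite{Y91}. We use his theorem. Colding and Cheeger--Colding extended it to Ricci curvature, as conjectured by Gromov \cite{Colding,CC1}.\\
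2. If $\epsilon$ may also depend on a lower volume bound, then $M$ carries a metric with $\Rm\ge0$, by Bamler, Cabezas-Rivas and Wilking \cite{BCW}, and Lemma \ref{lemma1} applies. Without a volume bound such a metric need not exist \cite{HST}.\\
3. With additional upper control on the curvature, almost parallel sections coming from the Bochner formula were used by Lott for spinors \cite{Lott}, and by Aubry, Colbois, Ghanaat and Ruh for $1$-forms \cite{ACGR}. Lemma \ref{frames} below is of the same kind.\\
4. Collapsing fibers under a lower sectional curvature bound are almost nonnegatively curved in a generalized sense \cite{Y91,KPT}. For our induction we need an actual metric on the fiber, with a bound on its curvature operator. Proposition \ref{prop2} supplies one.

\section{Proof of Proposition \ref{prop1}}

Propositions \ref{prop2} and \ref{prop3} are proved in the later sections, independently of this one. We use the basic theory of Alexandrov spaces from \cite{BGP}, and pass to subsequences without comment. A function is $\lambda$-concave if its second derivative along unit speed geodesics is at most $\lambda$. Smoothing always means the Riemannian convolution of Greene and Wu \cite{GW}, at a sufficiently small radius depending on $i$. It preserves Lipschitz and concavity constants up to an arbitrarily small error.

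Consider connected closed oriented $n$-manifolds $M_i$ with
\begin{equation}\label{sequence}
\diam(M_i)=1,\qquad \Rm(M_i)\ge-\epsilon_i,\qquad \epsilon_i\to0.
\end{equation}
Normalize the volume measures to have mass one, and let $\|\cdot\|$ be the $L^2$-norm. Put $D=d+d^*$ and $\Delta=D^2$. We have $|D\alpha|\le C|\nabla\alpha|$, and the Bochner formula gives
\begin{equation}\label{bochner}
\|\nabla\alpha\|^2\le\|D\alpha\|^2+C\epsilon_i\|\alpha\|^2.
\end{equation}
The Poincar\'e constant and the scalar heat kernel at time one are uniformly bounded \cite{LY}. The heat semigroup on forms is dominated by $e^{C\epsilon_it}$ times the scalar one \cite{Berard}. Hence a sum $\alpha$ of eigenforms with eigenvalues at most $L$ satisfies
\begin{equation}\label{sup}
\sup|\alpha|\le C(n,L)\|\alpha\|.
\end{equation}
In particular, the number of eigenvalues below $L$ is uniformly bounded \cite{Li}.

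Call a sequence of eigenvalues \emph{small} if it tends to zero; zero itself is allowed. Take orthonormal eigenforms with small eigenvalues. By (\ref{bochner}), (\ref{sup}) and the Poincar\'e inequality, their pointwise Gram matrix tends to the identity in $L^2$. So there are at most $\binom nq$ small eigenvalues in degree $q$. This includes Gallot's inequality.

\begin{lemma}\label{frames}
Suppose that $b_p(M_i)=\binom np$, with $0<p<n$. Put $H=\{\pm1\}$ if $n$ and $p$ are even, and $H=\{1\}$ otherwise. There are open sets $G_i\subset M_i$, oriented orthonormal coframes $\theta=(\theta^1,\dots,\theta^n)$ on $G_i$ defined up to the action of $H$, and Lipschitz functions $0\le\psi\le1$ with compact support in $G_i$, such that
\begin{equation}\label{good}
\|1-\psi\|+\|\nabla\psi\|+\|\nabla\theta\|_{L^2(G_i)}\to0.
\end{equation}
In these coframes, an orthonormal basis of harmonic $p$-forms converges uniformly on $G_i$ to a fixed basis of $\Lambda^p\R^n$.
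\end{lemma}

\begin{proof}
An orthonormal basis $\omega$ of harmonic $p$-forms is a bounded equivariant map from the oriented frame bundle to $(\Lambda^p\R^n)^{\binom np}$. Its distributions on the orbit space converge weakly. Take an orbit $SO(n)w$ in the support of the limit, and let $\rho$ be the distance from $\omega$ to this orbit. Then $|\nabla\rho|\le|\nabla\omega|$, so $\rho$ tends in $L^2$ to a constant. By the choice of $w$, the constant is zero. Thus $w$ is an orthonormal basis of $\Lambda^p\R^n$, and its stabilizer in $SO(n)$ is $H$.

Choose $\delta_i\to0$ with $(\|\rho\|+\|\nabla\omega\|)/\delta_i\to0$. Put $G_i=\{\rho<\delta_i\}$ and $\psi=\max(0,\min(1,2-4\rho/\delta_i))$. On $G_i$, nearest point projection to the orbit reduces the frame bundle to $H$, with $|\nabla\theta|\le C|\nabla\omega|$.
\end{proof}

Call a sequence (\ref{sequence}) \emph{exceptional} if $n\ge4$ is even and $\chi(M_i)\ge2^{n-1}$. By Gallot's inequality, this means that $b_q=\binom nq$ for all even $q$ and $b_q=0$ for all odd $q$.

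\begin{lemma}\label{dichotomy}
If $b_p(M_i)=\binom np$ with $0<p<n$, then a subsequence either has $b_1(M_i)=n$ or is exceptional.
\end{lemma}

\begin{proof}
By Poincar\'e duality we may assume that $2\le p\le n-2$.

Suppose first that there is no small eigenvalue in any odd degree. Then $H=\{\pm1\}$, since otherwise $\psi\theta^1$ would give one. So $n$ is even. For even $q$, the test forms $\psi\theta^I$, $|I|=q$, give $\binom nq$ small eigenvalues. These are zero, since $d$ and $d^*$ take the eigenforms to eigenforms of odd degree. The sequence is exceptional.

Now let $\alpha$ be a unit eigenform of odd degree with small eigenvalue. For some $I$, the component $\alpha_I$ has $\|\psi\alpha_I\|$ bounded below. The $n$ forms $\psi\alpha_I\theta^a$ are globally defined and mutually orthogonal, and their covariant derivatives tend to zero in $L^2$. Hence there are orthonormal eigenforms $\eta^1,\dots,\eta^n$ of degree one with small eigenvalues. It suffices to show that they are closed. Indeed, they are coclosed by the spectral gap on functions.

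Suppose that $s_i=\max_a\|d\eta^a\|>0$. Each $d\eta^a/s_i$ is zero or an eigenform with small eigenvalue. Its inner products with the forms $\eta^b\wedge\eta^c$ therefore tend to constants, and
\begin{equation}
\Big\|s_i^{-1}d\eta^a-\sum_{b<c}c^a_{bc}\,\eta^b\wedge\eta^c\Big\|\to0,
\end{equation}
with some $c^a_{bc}\ne0$. Let $d_0$ be the graded derivation of $\Lambda^*\R^n$ with these structure constants. For $|I|=p$ we get $\|s_i^{-1}d\eta^I-d_0\eta^I\|\to0$.

There are no small eigenvalues in degree $p$ besides the zero eigenvalues. So the positive ones are greater than a fixed $\lambda_0>0$. Let $\Pi$ be the spectral projection of $\Delta$ onto $[0,\lambda_0]$. Then $\Pi\,d\eta^I=d\,\Pi\eta^I=0$. On the other hand $\|\nabla(d_0\eta^I)\|\to0$, so $\|(1-\Pi)d_0\eta^I\|\to0$. It follows that $d_0$ vanishes on $\Lambda^p\R^n$.

For distinct $a,b,c$, choose $I$ containing $a$ but not $b$ or $c$. The coefficient of $\eta^{(I-\{a\})\cup\{b,c\}}$ in $d_0\eta^I$ is $\pm c^a_{bc}$, so $c^a_{bc}=0$. Hence $d_0\eta^a=\sum_{b\ne a}\lambda^a_b\,\eta^b\wedge\eta^a$, and $\sum_{a\in I}\lambda^a_b=0$ whenever $|I|=p$ and $b\notin I$. Since $p\le n-2$, all $\lambda^a_b$ vanish. This contradicts $d_0\ne0$.
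\end{proof}

\begin{lemma}\label{kummer}
The limit $X$ of a convergent exceptional sequence is homeomorphic to $T^m/\{\pm1\}$ for some $m\ge1$.
\end{lemma}

\begin{proof}
There is no small eigenvalue on $1$-forms. Otherwise, since $b_1=0$, applying $d$ would give a small positive eigenvalue on $2$-forms, in addition to the $\binom n2$ zero eigenvalues.

Apply Lemma \ref{frames} with $p=2$. Let $\widehat G_i$ be the double cover of $G_i$ on which $\theta$ is defined, with half the lifted measure. Let $e_a$ be the dual frame and $\sigma$ the deck involution, so that $\sigma^*\theta=-\theta$. In this proof, limits are taken along a nonprincipal ultrafilter.

Let $\cA$ be the algebra of uniformly bounded sequences of complex functions on $\widehat G_i$, modulo those tending to zero in $L^2$. It has a mean value and an inner product. For $k\in\R^n$, let $\cA_k$ consist of the elements having a bounded locally Lipschitz representative $u$ with
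\begin{equation}
\|\psi^2(e_au-\sqrt{-1}\,k_au)\|\to0\qquad(1\le a\le n).
\end{equation}
Then $\cA_k\cA_l\subset\cA_{k+l}$. Both $\sigma$ and complex conjugation take $\cA_k$ to $\cA_{-k}$. By integration by parts and (\ref{good}), elements of $\cA_k$ have mean zero if $k\ne0$.

We have $\cA_0=\C$. Indeed, if $u\in\cA_0$ is even under $\sigma$, the Poincar\'e inequality for $\psi^2u$ shows that $u$ is constant. If $u$ is odd, the spectral gap applied to $\psi^2u\theta^1$ shows that $u=0$. Consequently each nonzero $\cA_k$ is spanned by an element of modulus one, and $\Lambda=\{k:\cA_k\ne0\}$ is a subgroup of $\R^n$.

We next show that all eigenfunctions lie in $\bigoplus_k\cA_k$. For $\lambda>0$, let $\cE(\lambda)$ be the space of $L^2$-bounded sequences of complex forms with spectral support in intervals shrinking to $\lambda$, modulo null sequences. By (\ref{sup}) it is finite-dimensional, and its elements are uniformly bounded.

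Identify forms with the Clifford algebra, and put $\tau=\psi\,\theta^a\wedge\theta^b$. Right Clifford multiplication satisfies
\begin{equation}
|D(\alpha\cdot\tau)-(D\alpha)\cdot\tau|\le C|\alpha|\,|\nabla\tau|.
\end{equation}
Given $\alpha\in\cE(\lambda)$, split it into parts $\alpha_\pm$ in the positive and negative spectral subspaces of $D$. Then $\|(D\mp\sqrt\lambda)(\alpha_\pm\cdot\tau)\|\to0$. So $\alpha\cdot\tau$ differs from an element of $\cE(\lambda)$ by $o(1)$ in the graph norm of $D$. By (\ref{bochner}) the same holds in $W^{1,2}$, and it holds separately in each degree.

If $\alpha$ is a $1$-form, the degree one part of $\alpha\cdot\tau$ is $\pm\psi(\alpha_a\theta^b-\alpha_b\theta^a)$. Products of two skew matrices span all $n\times n$ matrices. Applying the construction twice therefore gives, for all $a,b$, a $1$-form $\beta\in\cE(\lambda)$ with
\begin{equation}\label{component}
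\|\beta-\psi^2\alpha_a\theta^b\|_{W^{1,2}}\to0.
\end{equation}

Let $\cV\subset\cA$ be spanned by the functions in $\cE(\lambda)$, which are even, and the components of the $1$-forms in $\cE(\lambda)$, which are odd. Using these representatives, put $\partial_au=\psi^2e_au$, modulo $L^2$-null sequences. If $u$ is even, this is a component of $du$. If $u$ is odd, it is $-d^*\beta$, where $\beta\in\cE(\lambda)$ approximates $\psi^2u\theta^a$ as in (\ref{component}). In both cases it depends only on $u\in\cA$ and lies in $\cV$.

Integration by parts shows that the operators $\partial_a$ on $\cV$ are skew-adjoint. For $u,v\in\cV$, Stokes' theorem and (\ref{good}) give
\begin{equation}
\int_{\widehat G_i}d(\psi^2u)\wedge d(\psi^2\bar v)\wedge*(\theta^a\wedge\theta^b)\to0.
\end{equation}
Here and below, integrals of $n$-forms are divided by the volume. Thus $\langle\partial_au,\partial_bv\rangle=\langle\partial_bu,\partial_av\rangle$, so the $\partial_a$ commute. Diagonalizing them shows that $\cV$ is a sum of spaces $\cA_k$, and it is invariant under $\sigma$. The identity $\sum_a\|\partial_au\|^2=\lambda\|u\|^2$ for even $u\in\cV$ shows that $|k|^2=\lambda$ for each $k$ that occurs.

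Conversely, let $0\ne k\in\Lambda$, and let $u\ne0$ be an even element of $\cA_k+\cA_{-k}$. The functions $\psi^2u$ have bounded energy, and their means tend to zero. So $u$ is not orthogonal to all the $\cE(\lambda)$. Hence $\cA_k$ occurs in one of the spaces $\cV$. It follows that $\Lambda$ is discrete. Let $m$ be its rank.

For $k$ in a basis of $\Lambda$, choose $u_k\in\cA_k$ of modulus one with $\sigma u_k=\bar u_k$. Extend multiplicatively to $\Lambda$, and write $u_k=c_k+\sqrt{-1}\,s_k$. The $c_k$ span an algebra isomorphic to that of the even trigonometric polynomials on $T^m=\Hom(\Lambda,S^1)$. The mean value corresponds to Haar measure.

We have shown that this algebra is exactly the span of the sequences of eigenfunctions with bounded eigenvalue. These are uniformly Lipschitz, so they converge to functions on $X$. As the limit measure has full support, the algebra embeds in $C(X)$. Its image is dense. Indeed, $e^{-t\Delta}$ moves a $1$-Lipschitz function by at most $C\sqrt t$ for $t\le1$, and the resulting eigenfunction expansion converges uniformly, independently of $i$, by the heat kernel bound; compare \cite{CC3}.

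All moments of a real element of the algebra agree on $X$ and on $T^m$. So the two supremum norms agree. Hence $C(X)\cong C(T^m/\{\pm1\})$, which proves the lemma, since $\diam(X)=1$ excludes $m=0$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop1} :}

It is enough to treat oriented manifolds. For part 2 this is clear. For part 1, suppose that the orientation cover is a torus. The deck involution acts trivially on $H^p$, hence by $\pm1$ on $H^1$. The minus sign would give Lefschetz number $2^n$. So $b_1(M)=n$, and \cite{Y91} applies.

We use induction on $n$. By Lemma \ref{dichotomy} and \cite{Y91}, it remains to show that there is no exceptional sequence. Suppose that there is one. A connected double cover of $M_i$ would have bounded diameter and Euler characteristic $2^n$, contradicting Gallot's inequality. Therefore
\begin{equation}\label{nocover}
H^1(M_i;\Z_2)=0
\end{equation}
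for large $i$. Let $X$ and $m$ be as in Lemma \ref{kummer}.

For a closed set $A\subset M_i$, duality gives an exact sequence, with $\Z_2$ coefficients and \v Cech cohomology,
\begin{equation}\label{duality}
H^1(M_i)\to H^1(A)\to H_{n-2}(M_i-A).
\end{equation}
It is natural in $A$. By (\ref{nocover}), the second map is injective.

\medskip\noindent{\bf Case 1. $m\ge3$.}\medskip

Let $z_a$ be the $2^m$ singular points of $T^m/\{\pm1\}$. Their complement has a connected double cover. Choose a loop in the complement with nontrivial monodromy, and choose $R$ so that the balls $B(z_a,2R)$ are disjoint and miss the loop. Take $r$ from Proposition \ref{prop3}, for all the $z_a$.

Let $A'$ and $A''$ be the complements in $M_i$ of the open balls of radii $r$ and $R$, respectively, around points converging to the $z_a$. Since $X-\{z_a\}$ is a manifold, the Gromov--Hausdorff approximation can be taken to be continuous on $A'$. Pulling back the double cover gives a class in $H^1(A';\Z_2)$. Its restriction to $A''$ is nonzero, as one sees by approximating the loop. By Proposition \ref{prop3}, the image of this restriction in $H_{n-2}(M_i-A'')$ is zero. This contradicts the injectivity in (\ref{duality}).

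\medskip\noindent{\bf Case 2. $m=2$.}\medskip

Now $X$ is a $2$-sphere. For $n=4$ we use a theorem of Yamaguchi \cite{Y12}. It states that closed orientable $4$-manifolds which collapse, with sectional curvature at least $-1$, to a compact Alexandrov surface without boundary are eventually homeomorphic to $S^2$-bundles or Seifert $T^2$-bundles over that surface. So $\chi(M_i)$ is $4$ or $0$, rather than $8$.

Suppose that $n\ge6$. For small $\delta$, all points of $X$ outside a finite set $\{z_1,\dots,z_\nu\}$ are $(2,\delta)$-strained. We may take $\nu\ge1$. We use the fibration theorem of \cite{Y96,Perelman}, in the local form given in \cite{ShY}. For a compact subsurface $X'\subset X-\{z_a\}$ and large $i$, it gives a compact domain $A'\subset M_i$ and a locally trivial fibration $\pi_i:A'\to X'$. The map $\pi_i$ is $o(1)$-close to the Gromov--Hausdorff approximation, and $A'$ contains the points lying over any fixed compact part of the interior of $X'$. Let $F$ be the fiber.

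Let $k,l$ be a basis of $\Lambda$. Choose $x_0\in X-\{z_a\}$ with tangent cone $\R^2$ at which the function $s_ks_l=\frac12(c_{k-l}-c_{k+l})$ does not vanish. Let $X''$ be the complement of small disjoint open disks around the $z_a$, with $x_0$ in its interior. Choose $R$ so that the disks contain the balls $B(z_a,2R)$, and take $r$ from Proposition \ref{prop3}. Let $X'$ be the complement of smaller disks, contained in the balls $B(z_a,r/2)$. Put $A''=\pi_i^{-1}(X'')$.

Blow up at $x_0$, sufficiently slowly, to get an admissible sequence converging to $\R^2$. Proposition \ref{prop2} gives connected closed $(n-2)$-manifolds $N_i$ with $\Rm\cdot\diam^2\ge-o(1)$. Sets of the form $\Phi_i(B^2(\rho)\times N_i)$ and preimages of disks under $\pi_i$ can be nested alternately. The inclusions between sets of the same kind are homotopy equivalences. Hence $F$ is homotopy equivalent to $N_i$.

We claim that $H^2(M_i;\R)\to H^2(F;\R)$ has rank at least $\binom{n-2}2$ for infinitely many $i$. Choose a small closed disk $B\subset X''$ around $x_0$ on which $(c_k,c_l)$ is injective and $s_ks_l\ne0$. Let $\zeta\ge0$ be a bump function on $\R^2$, supported in the image of the interior of $B$. Represent $c_k,c_l$ by sums of eigenfunctions $f,f'$. Put
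\[
\beta=\zeta(f,f')\,df\wedge df'
\]
on $\pi_i^{-1}(B)$, and extend by zero. For large $i$, this is a smooth closed form.

Let $\omega$ be a harmonic $2$-form and $\omega'$ a product of $(n-4)/2$ harmonic $2$-forms. Let $\omega_0,\omega_0'\in\Lambda^*\R^n$ be their limits, as in Lemma \ref{frames}. The components of $df\wedge df'$ in $\cA$ are those of $s_ks_l\,k\wedge l$. Therefore, along the ultrafilter,
\begin{equation}
\int_{M_i}\beta\wedge\omega\wedge\omega'\to c*(k\wedge l\wedge\omega_0\wedge\omega_0'),\qquad c\ne0.
\end{equation}
The limiting pairing of $\Lambda^2\R^n$ with $\Lambda^{n-4}\R^n$ has rank $\binom{n-2}2$. The integral vanishes if $\omega$ is exact on $\pi_i^{-1}(B)$. This proves the claim.

By Gallot's inequality and the induction hypothesis, $N_i$ is a torus, and $H^2(M_i;\R)\to H^2(F;\R)$ is onto. So the monodromy of $\pi_i$ acts trivially on $\Lambda^2H^1(F;\Z)$. It acts by $\pm1$ on $H^1(F;\Z)$, and hence trivially on $H^1(F;\Z_2)$. The base is homotopy equivalent to a wedge of $\nu-1$ circles, so
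\begin{equation}
H^1(A';\Z_2)\cong H^1(A'';\Z_2)\cong\Z_2^{(\nu-1)+(n-2)}.
\end{equation}
The map from this group to $H_{n-2}(M_i-A'')$ factors through the sum of the maps (\ref{inclusion}) at the $z_a$. It therefore has rank at most $\nu$. Since $n>3$, this contradicts the injectivity in (\ref{duality}).

\medskip\noindent{\bf Case 3. $m=1$.}\medskip

Here $X=[0,1]$. We construct another exceptional sequence whose limit has dimension at least two.

Let $f$ and $f'$ be the distance functions from points of $M_i$ converging to $1$ and $0$. Over the middle of the interval, their smoothings $\tilde f,\tilde f'$ have almost opposite gradients, of almost unit length. So $M_i$ is the union of
\[
U=\{\tilde f\ge\max f-\tfrac14\},\qquad U'=\{\tilde f'\ge\max f'-\tfrac14\}
\]
and a product region. As $\partial U$ has odd dimension, $\chi(M_i)=\chi(U)+\chi(U')$. We may assume that $\chi(U)\ge2^{n-2}$.

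Let $p_i$ be a maximum point of $f$, and let $\ell(t)$ be the diameter of $\{f\ge\max f-t\}$. This set contains $B(p_i,t)$, so $\ell(t)\ge2t$ for very small $t$. Also $\ell(t)\to t$ uniformly on compact subsets of $(0,1)$. Let $t_i$ be the largest $t\le\frac14$ with $\ell(t)\ge\frac32t$. Then $t_i\to0$, $\ell(t_i)=\frac32t_i$, and $\ell(t)\le\frac32t$ on $[t_i,\frac14]$.

Suppose that $\max f-f(x)\in[t_i,\frac14]$. Along any shortest geodesic from $x$ to $p_i$, the function $f$ is $2$-concave. Its initial derivative is thus at least $\frac23-\frac38>\frac14$. The bound $\frac14$ also holds for $\tilde f$ on the corresponding region. Hence $V=\{\tilde f\ge\max f-t_i\}$ is diffeomorphic to $U$.

Rescale distances and $f$ by $1/t_i$. The limit of $(M_i,p_i)$ is noncompact. From each of its points there is a ray along which the limit of $f-\max f$ decreases at unit speed. If the limit space were a line or a half-line, this function would be minus the distance from the basepoint, the basepoint being the endpoint in the second case. Then $\ell(t_i)/t_i$ would tend to $2$ or $1$. So the limit has dimension at least two.

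In the rescaled metric $g$, the function $\tilde f$ is $o(1)$-concave on bounded sets. The domain $V$ contains $B(p_i,\frac12)$, lies in $B(p_i,2)$, and contains the shortest geodesics from its points to $p_i$. The second fundamental form of $\partial V$ is at least $-\delta_i$, for some positive $\delta_i\to0$.

Let $w$ be a smoothing of $\frac12d(p_i,\cdot)^2$. It is $2$-concave. By the derivative estimate above, its outward normal derivative on $\partial V$ is at least $\frac15$. So $\partial V$ is strictly convex for $e^{20\delta_iw}g$. By the conformal change formula (\ref{conformal}) below, this metric still has $\Rm\ge-o(1)$.

We double $V$ as in \cite{Guijarro}. In the new metric, the distance $\rho$ to $\partial V$ is smooth and concave on a thin collar. Choose a concave nondecreasing function $\gamma$ of very small height, smooth on $(0,\infty)$, which is a positive multiple of $\sqrt\rho$ near zero and becomes constant inside the collar. Then
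\[
\{(x,s)\in V\times\R:|s|=\gamma(\rho(x))\}
\]
is a smooth closed orientable hypersurface with semidefinite second fundamental form. By the Gauss equation it has $\Rm\ge-o(1)$. It has bounded diameter, contains an almost isometric copy of $B(p_i,\frac18)$, and has Euler characteristic $2\chi(U)\ge2^{n-1}$. After normalizing the diameter, we have an exceptional sequence whose limit has dimension at least two. This was excluded in Cases 1 and 2. \qed

\section{Proof of Proposition \ref{prop2}}

We regard $\Rm$ as a quadratic form on $\Lambda^2TM$. For symmetric bilinear forms $S,T$, let $S\wedge T$ be the restriction of $S\otimes T$ to $\Lambda^2TM$, normalized so that $g\wedge g$ is the curvature of the unit sphere. If $S,T\ge0$, then $S\wedge T\ge0$. Expanding $(P+S)\wedge(P\pm T)+(P-S)\wedge(P\mp T)$ shows that
\begin{equation}\label{wedge}
-P\le S,T\le P\quad\Longrightarrow\quad -P\wedge P\le S\wedge T\le P\wedge P.
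\end{equation}
The conformal change formula reads
\begin{equation}\label{conformal}
\Rm(e^{2\phi}g)=e^{2\phi}\Big(\Rm(g)-2\big(\Hess\phi-d\phi\otimes d\phi+\tfrac12|d\phi|^2g\big)\wedge g\Big).
\end{equation}

Take distance functions from points approximating $(\mp L_ie_j,y)$, where $L_i\to\infty$ slowly and $1\le j\le k$. Smooth them, and subtract constants so that they vanish at $p_i$. This gives $(1+o(1))$-Lipschitz, $o(1)$-concave functions $f_j^\pm$ converging to the coordinates $\pm x_j$.

At a point $x$ in a bounded region, let $v_j^\pm$ be the direction of a shortest geodesic to a point approximating $x\pm e_j$. Concavity gives $df_j^\pm(v_j^\pm)\ge1-o(1)$, so $\nabla f_j^\pm=v_j^\pm+o(1)$. By Toponogov's theorem, the $v_j^+$ are almost orthonormal and $v_j^-=-v_j^++o(1)$. Put
\begin{equation}
\pi_j=\tfrac12(f_j^+-f_j^-),\qquad u=\tfrac12\sum_j(f_j^++f_j^-).
\end{equation}
After decreasing $R_i\to\infty$, we have numbers $\delta=\delta_i$ with $\delta R_i\to0$ such that, on $B(p_i,R_i)$,
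\begin{gather}
\Rm\ge-\delta,\qquad \Hess f_j^\pm\le\delta g,\qquad |u|+|du|\le\delta,\label{errors}\\
|d(f_j^++f_j^-)|\le\delta,\qquad |\langle d\pi_j,d\pi_l\rangle-\delta_{jl}|\le\delta.\label{errors2}
\end{gather}
In particular $\pi=(\pi_1,\dots,\pi_k)$ is a submersion. Let $N=N_i$ be the component of $p_i$ in $\pi^{-1}(0)\cap B(p_i,R_i)$.

\medskip\noindent{\bf Proof of 1.}
The second fundamental form of $N$ can be large and indefinite. The point is that it is dominated by the Hessian of $u$. Put
\[
P=k\delta g-\Hess u,\qquad S_j=\Hess\pi_j.
\]
Then $P$ is half the sum of the nonnegative forms $\delta g-\Hess f_j^\pm$, and $S_j$ is half the difference of two of them. So $-P\le S_j\le P$.

Restrict all forms to $TN$, and let $(G^{jl})$ be the inverse of the Gram matrix of the $d\pi_j$. The Gauss equation and (\ref{wedge}) give
\begin{equation}
\Rm(g|_N)=\Rm+\sum_{j,l}G^{jl}S_j\wedge S_l\ge-\delta\,g\wedge g-2k\,P\wedge P.
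\end{equation}
We have $\Hess_Nu=\Hess u-\sum_ja_jS_j$, with $\sum_j|a_j|=O(\delta)$. Thus $Q=k\delta g-\Hess_Nu$ satisfies $Q\ge\frac12P\ge0$, and
\begin{equation}
\Rm(g|_N)\ge-\delta\,g\wedge g-8k\,Q\wedge Q.
\end{equation}

We remove the negative term in two steps. First put $g'=g|_N+16k\,du\otimes du$. This is the metric of a graph in $N\times\R$. With $\mu=(1+16k|du|_N^2)^{-1}\in[\frac12,1]$, we have
\begin{equation}
\Rm(g')=\Rm(g|_N)+16k\mu\,\Hess_Nu\wedge\Hess_Nu,\qquad \Hess_{g'}u=\mu\Hess_Nu.
\end{equation}
Substituting $\Hess_Nu=k\delta g-Q$, and using $g\le g'$, gives
\begin{equation}
\Rm(g')\ge-\delta\,g'\wedge g'-32k^2\delta\,Q\wedge g'.
\end{equation}
Now put $\kappa=32k^2\delta$ and $h_i=e^{2\kappa u}g'$. In (\ref{conformal}), the Hessian term satisfies
\[
-2\kappa\Hess_{g'}u\wedge g'\ge\kappa\,Q\wedge g'-2\kappa k\delta\,g'\wedge g'.
\]
The terms involving $Q$ cancel, so $\Rm(h_i)\ge-C\delta$. Also, $h_i$ is $(1+o(1))$-biLipschitz to the induced metric.

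It remains to identify the limit. Let $x,x'\in\pi^{-1}(0)$ lie in a bounded region, and let $\gamma$ be a shortest geodesic in $M_i$ from $x$ to $x'$. By (\ref{errors}) and (\ref{errors2}), the derivatives of $f_j^+\circ\gamma$ and $f_j^-\circ\gamma$ are almost nonincreasing and have almost zero sum. So both are almost constant. Since $\pi(x)=\pi(x')$, we get $|d\pi(\gamma'(0))|=o(1)$, uniformly in $x\ne x'$.

Thus at each such $x$ there is a unit vector tangent to $\pi^{-1}(0)$ along which $d(\cdot,x')$ decreases at rate $1-o(1)$. It follows that $x$ and $x'$ are joined in $\pi^{-1}(0)$ by a path of length at most $(1+o(1))d(x,x')$. Finally, a point at which $\pi=o(1)$ lies within $o(1)$ of $\pi^{-1}(0)$, by horizontal lifting. Hence $(N_i,h_i,p_i)$ is admissible and converges to $(Y,y)$.

\medskip\noindent{\bf Proof of 2.}
Let $\Phi_i(w,x)$ be the endpoint of the lift of $t\mapsto tw$, $0\le t\le1$, which starts at $x$ and is orthogonal to the fibers of $\pi$. Lifting backwards gives a smooth inverse. The lift has length at most $(1+o(1))|w|$ and changes $\pi$ by $w$. So its limit is a segment in an $\R^k$-factor. Both assertions follow. \qed

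\section{Proof of Proposition \ref{prop3}}

Homology in this section has $\Z_2$ coefficients. The proof combines sums of concave functions of distances, as in Perelman \cite{Perelman} and Kapovitch \cite{Kapovitch}, with the convex exhaustion of Cheeger and Gromoll \cite{CG}. We begin with a form of Morse theory for partially concave functions; compare Wu \cite{Wu}.

On an open subset $O$ of a Riemannian $n$-manifold, consider a finite sum $u=\sum_\alpha\phi_\alpha(d_\alpha)$. Here $d_\alpha>0$ is the distance from a compact set, realized by shortest geodesics, and $\phi_\alpha$ is smooth with $\phi_\alpha'>0$. Suppose that $d_\alpha$ is $\lambda_\alpha$-concave, with $\lambda_\alpha$ continuous. A \emph{balanced measure} at $x$ is a probability measure $\mu$ on tuples $(v_\alpha)$, where $v_\alpha\in T_xM$ is the direction of a shortest geodesic to the $\alpha$-th set, such that
\begin{equation}\label{balanced}
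\int\sum_\alpha\phi_\alpha'v_\alpha\,d\mu=0.
\end{equation}
Put
\begin{equation}
H_\mu=\int\sum_\alpha\big(\phi_\alpha'\lambda_\alpha\,g+\phi_\alpha''\,v_\alpha\otimes v_\alpha\big)\,d\mu.
\end{equation}

\begin{lemma}\label{morse}
Let $n\ge3$, and suppose that $A=\{x\in O:u(x)\ge c\}$ is compact. Suppose that for every balanced measure $\mu$ at a point of $A$, the form $H_\mu$ has negative trace on every $(n-2)$-plane. Then every $(n-2)$-cycle in $\{u>c\}$ bounds in $A$.
\end{lemma}

\begin{proof}
The function $u$ is semiconcave. Almost everywhere, $\nabla u=-\sum\phi_\alpha'v_\alpha$ and $\Hess u$ is bounded above by the integrand of $H_\mu$. The singular part of the distributional Hessian is nonpositive. Let $u_\eta$ be the convolution at radius $\eta$. Up to errors tending to zero with $\eta$, its gradient is the local average of these gradients, and its Hessian is at most the local average of these upper bounds.

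Suppose that $x_\eta\in A$ are critical points of $u_\eta$ converging to $x$. The distributions of $(v_\alpha)$ used in the averages subconverge to a balanced measure at $x$. So for small $\eta$, the Hessian of $u_\eta$ at each critical point in $A$ has negative trace on every $(n-2)$-plane. In particular it has at least three negative eigenvalues. The same is true of a nearby Morse function. A regular superlevel set of this function contains the cycle, lies in $A$, and is built from handles of index at most $n-3$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop3} :}

We use induction on $n$. For $n=2$ the statement is that balls are connected, so let $n\ge3$. Put $\ell=\min(\dim(X),3)$. By the \emph{rank} of a subset of $B(p_i,R)$ we mean the dimension of the image of its $H_{n-2}$ in $H_{n-2}(B(p_i,R))$. Suppose that the proposition fails. Then along a subsequence there are $r_i\to0$ such that $B(p_i,r_i)$ has rank at least $4-\ell$.

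For small $\delta$, the space of directions at $p$ contains at least $c\,\delta^{1-\ell}$ geodesic directions which are $4\delta$-separated. Choose points $q_\beta$ along them, so close to $p$ that their comparison angles at $p$ exceed $3\delta$. Lift these points to $M_i$. At any $x\in M_i$ with $d(x,p_i)=o(1)$, any directions $v_\beta$ of shortest geodesics to the $q_\beta$ are $2\delta$-separated. At most $C(n)\delta^{2-\ell}$ such vectors lie within $\delta$ of a given $(\ell-1)$-dimensional subspace. We fix $\delta$ so small that there are at least three $q_\beta$, and that
\begin{equation}\label{span}
\max_\beta\,\operatorname{dist}(v_\beta,L)\ge\delta
\quad\text{for every subspace }L\subset T_xM_i\text{ of dimension }\ell-1.
\end{equation}

Consider all balls $B(x,s)$ of rank at least $4-\ell$ with $d(x,p_i)\le\sqrt{r_i}-\sqrt s$. For fixed $i$, their radii are bounded below, since sufficiently small balls are contractible. Choose one, $B(x_i,s_i)$, whose radius is at most twice the infimum. For every fixed $C$ and large $i$, it follows that
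\begin{equation}\label{minimal}
\text{no ball }B(x,s_i/4)\text{ with }d(x,x_i)\le Cs_i\text{ has rank at least }4-\ell.
\end{equation}
From now on we rescale distances by $1/s_i$. Rank still refers to the original ball $B(p_i,R)$, which eventually contains every bounded region of the rescaled manifold. Let $(X',x_\infty)$ be the limit of $(M_i,x_i)$.

Put $b_\beta=d(q_\beta,\cdot)-d(q_\beta,x_i)$. Put $b_0=d(\partial B(x_i,L_i),\cdot)-L_i$, where $L_i\to\infty$ slowly. These functions are $o(1)$-concave on bounded sets. So is
\begin{equation}
F_i=b_0-\sum_\beta e^{-b_\beta}.
\end{equation}
They converge to concave functions $b_\beta$, $b_0$ and $F$ on $X'$.

Since $L_i$ grows slowly, $b_0$ decreases at unit speed along every ray from $x_\infty$. A closed noncompact convex set containing $x_\infty$ contains such a ray. So the superlevel sets of $b_0$, and hence those of $F$, are compact. Below, superlevel sets in $M_i$ are taken inside a sufficiently large fixed ball.

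\medskip\noindent{\bf Case 1. $\ell=3$.}\medskip

For $u=F_i$, on a bounded region, we have
\begin{equation}\label{HF}
H_\mu\le o(1)g-c\int\sum_\beta v_\beta\otimes v_\beta\,d\mu,\qquad c>0.
\end{equation}
Given an $(n-2)$-plane $E$, apply (\ref{span}) to $E^\perp$. The trace of $H_\mu$ on $E$ is at most $o(1)-c\delta^2<0$. By Lemma \ref{morse}, $B(x_i,1)$ has rank zero. This is a contradiction.

\medskip\noindent{\bf Case 2. $\ell=2$.}\medskip

Let $S\subset X'$ be the set on which $F$ is maximal. It is compact and convex. Along a geodesic in $S$, each concave summand of $F$ is affine. If $b$ is concave and $e^{-b}$ is affine, then $b$ is constant. So every $b_\beta$, and hence $b_0$, is constant on $S$. Choose sets $S_i\subset M_i$ converging to $S$.

We will use the upward gradient flow of a smoothing of $F_i$. By concavity, its speed on a bounded region is at least $c(\max F-F_i)-o(1)$. Given $\eta>0$, it therefore carries any fixed bounded set into $\{F_i>\max F-\eta\}$ in a bounded time, for large $i$. Over bounded times the flow is $(1+o(1))$-Lipschitz. It moves the points of $S_i$ by $o(1)$, since $F_i$ can increase by only $o(1)$ along their trajectories.

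In particular there are $\eta_i\to0$ such that the open $\eta_i$-neighborhood $O_i$ of $S_i$ has rank at least two. By (\ref{minimal}), $S$ is not a point. Put $j=\dim(S)\ge1$, choose $y\in S$ with $T_yS=\R^j$, and choose $y_i\in S_i$ converging to $y$. By the splitting theorem $T_yX'=\R^j\times Y$, where $Y$ is a cone and $T_yS=\R^j\times\{0\}$.

The shortest geodesics from $y_i$ to the $q_\beta$ converge to rays, which make positive angles with each other by comparison. Along the $\beta$-th ray, the $1$-Lipschitz function $b_\beta$ decreases at unit speed. As $b_\beta$ is constant on $S$, the ray realizes the distance to $S$. Its direction therefore lies in $\{0\}\times Y$. There are at least three such directions, so $\dim(Y)\ge2$.

We now use the induction hypothesis to move a nontrivial cycle off $y$. For $t>0$, put
\begin{equation}
\Omega_i(t)=\{z:\ d(z,y_i)\ge t,\ \ d(z,S_i)\le\tfrac14d(z,y_i)\}.
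\end{equation}
These sets are uniformly bounded.

\begin{lemma}\label{puncture}
There is a $t>0$ such that $\Omega_i(t)$ has positive rank for infinitely many $i$.
\end{lemma}

\begin{proof}
Otherwise $\Omega_i(t_i)$ has rank zero for every sequence $t_i$ tending to zero slowly enough. Rescale further by $1/t_i$. We may assume that $(M_i,y_i)$ converges to $\R^j\times Y$, that $S_i$ converges to $\R^j\times\{0\}$, and that $\eta_i/t_i\to0$. Let $N_i$ and $\Phi_i$ be given by Proposition \ref{prop2}. For fixed $0<\rho\le\frac1{10}$, put
\[
W_\rho=O_i\cup\Phi_i\big(B^j(2)\times B_{N_i}(y_i,\rho)\big),\qquad
K_\rho=\Phi_i\big(\overline{B^j(3/2)}\times B_{N_i}(y_i,\rho)\big).
\]
For large $i$, $K_\rho$ is closed in $W_\rho$. Excision gives an exact sequence, natural in $\rho$,
\begin{equation}
H_{n-2}(W_\rho-K_\rho)\to H_{n-2}(W_\rho)\to H_{n-j-2}(B_{N_i}(y_i,\rho)).
\end{equation}
For $\rho=\frac1{10}$, the map from $H_{n-2}(O_i)$ to the last group factors through the corresponding group for any smaller fixed radius. The $N_i$ have dimension $n-j<n$ and converge to $Y$. By the induction hypothesis, the map has rank at most one.

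Since $O_i$ has rank at least two, the kernel contains a class which is nonzero in $B(p_i,R)$. So $W_{1/10}-K_{1/10}$ has positive rank. In the current scale, its points have distance at least $1$ from $y_i$ and at most $\frac1{10}+o(1)$ from $S_i$. It therefore lies in $\Omega_i(t_i)$, a contradiction.
\end{proof}

Return to the scale of $X'$, and fix $t$ as in Lemma \ref{puncture}. Take a cycle in $\Omega_i(t)$ which is nonzero in $B(p_i,R)$. Under the gradient flow, for a bounded time, a point $z$ of the cycle stays within $\frac14d(z,y_i)+o(1)$ of a point of $S_i$ nearest to $z$. Thus, for any $\eta>0$ and large $i$ in our subsequence, the cycle is homologous to one in
\begin{equation}\label{position}
\{F_i>\max F-\eta\}\cap\{d(\cdot,y_i)\ge t/3\}.
\end{equation}
We finish by showing that every cycle in this set bounds, if $\eta$ is small.

Write $d=d(\cdot,y_i)$ and $a=4n$. For small $\epsilon>0$, consider
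\begin{equation}
u=F_i-\epsilon\,d^{-a},\qquad c_0=\max F-\epsilon\,(t/4)^{-a},\qquad A=\{u\ge c_0\}.
\end{equation}
We first fix $\epsilon$, and then let $i\to\infty$. Let $\kappa$ denote any quantity that can be made arbitrarily small by taking $\epsilon$ small and then $i$ large. The constants $c,C$ below do not depend on $\epsilon$.

The set $A$ is compact. On $A$ we have $t/5\le d\le C$ and $d(\cdot,S_i)\le\kappa$. If $\eta$ is small enough, depending on $\epsilon$, then $u>c_0$ on the set (\ref{position}).

Let $\mu$ be a balanced measure at $x\in A$, and let $v$ be the direction of any shortest geodesic from $x$ to $y_i$. For $\alpha=0$ or $\alpha=\beta$ we have $|b_\alpha(x)-b_\alpha(y_i)|\le\kappa$, since the limit function is constant on $S$. The first variation formula and concavity give $\langle v_\alpha,v\rangle\le\kappa$, for every choice of $v_\alpha$.

Pair (\ref{balanced}) with $v$. The term coming from $d^{-a}$ is $O(\epsilon)$, and the other coefficients $\phi_\alpha'$ lie between $c$ and $C$. The one-sided bounds therefore imply
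\begin{equation}\label{orthogonal}
\int\sum_\beta|\langle v_\beta,v\rangle|\,d\mu\le\kappa.
\end{equation}

Let $E\subset T_xM_i$ be an $(n-2)$-plane, and let a superscript $E$ denote projection to it. Let $v_*$ be the entry of a tuple that points to $y_i$. The function $d$ is $2/d$-concave. Together with (\ref{HF}), this gives
\begin{align}\label{trace}
\operatorname{tr}_EH_\mu\le{}&o(1)-c\int\sum_\beta|v_\beta^E|^2\,d\mu\\
&+\epsilon a\,d^{-a-2}\Big(2(n-2)-(a+1)\int|v_*^E|^2\,d\mu\Big).\notag
\end{align}
If the first integral is at least $\sqrt\epsilon$, the right side is at most $o(1)-c\sqrt\epsilon+C\epsilon<0$.

Suppose instead that it is less than $\sqrt\epsilon$. Fix any direction $v$ to $y_i$. By (\ref{orthogonal}), there is a tuple for which $|v_\beta^E|\le\kappa$ and $|\langle v_\beta,v\rangle|\le\kappa$ for all $\beta$. If $|v^E|^2<\frac12$, all these $v_\beta$ lie within $\kappa$ of the line in $E^\perp$ orthogonal to $v$. This contradicts (\ref{span}). Hence $|v^E|^2\ge\frac12$ for every such $v$. The expression in parentheses in (\ref{trace}) is then at most $-4$, and again the trace is negative for large $i$.

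By Lemma \ref{morse}, our cycle bounds in $A$, which lies in the original ball $B(p_i,R)$. This contradiction proves the proposition. \qed

\begin{thebibliography}{99}\bibitem{ACGR} E. Aubry, B. Colbois, P. Ghanaat and E. Ruh, ``Curvature, Harnack's Inequality, and a Spectral Characterization of Nilmanifolds'', Ann. Global Anal. Geom. 23, p. 227-246 (2003)

\bibitem{BCW} R. Bamler, E. Cabezas-Rivas and B. Wilking, ``The Ricci Flow under Almost Non-Negative Curvature Conditions'', Invent. Math. 217, p. 95-126 (2019)

\bibitem{Berard} P. B\'erard, ``From Vanishing Theorems to Estimating Theorems: the Bochner Technique Revisited'', Bull. Amer. Math. Soc. 19, p. 371-406 (1988)

\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman, ``A. D. Alexandrov Spaces with Curvature Bounded Below'', Russian Math. Surveys 47, p. 1-58 (1992)

\bibitem{CC1} J. Cheeger and T. Colding, ``On the Structure of Spaces with Ricci Curvature Bounded Below I'', J. Diff. Geom. 46, p. 406-480 (1997)

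\bibitem{CC3} J. Cheeger and T. Colding, ``On the Structure of Spaces with Ricci Curvature Bounded Below III'', J. Diff. Geom. 54, p. 37-74 (2000)

\bibitem{CG} J. Cheeger and D. Gromoll, ``On the Structure of Complete Manifolds of Nonnegative Curvature'', Ann. Math. 96, p. 413-443 (1972)

\bibitem{Colding} T. Colding, ``Ricci Curvature and Volume Convergence'', Ann. Math. 145, p. 477-501 (1997)

\bibitem{Gallot} S. Gallot, ``Estim\'ees de Sobolev Quantitatives sur les Vari\'et\'es Riemanniennes et Applications'', C. R. Acad. Sci. S\'er. I Math. 292, p. 375-377 (1981)

\bibitem{GM} S. Gallot and D. Meyer, ``Op\'erateur de Courbure et Laplacien des Formes Diff\'erentielles d'une Vari\'et\'e Riemannienne'', J. Math. Pures Appl. 54, p. 259-284 (1975)

\bibitem{GW} R. Greene and H. Wu, ``$C^\infty$ Approximations of Convex, Subharmonic, and Plurisubharmonic Functions'', Ann. Sci. \'Ecole Norm. Sup. 12, p. 47-84 (1979)

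\bibitem{Guijarro} L. Guijarro, ``Improving the Metric in an Open Manifold with Nonnegative Curvature'', Proc. Amer. Math. Soc. 126, p. 1541-1545 (1998)

\bibitem{HST} M. Herrmann, D. Sebastian and W. Tuschmann, ``Manifolds with Almost Nonnegative Curvature Operator and Principal Bundles'', Ann. Global Anal. Geom. 44, p. 391-399 (2013)

\bibitem{Kapovitch} V. Kapovitch, ``Regularity of Limits of Noncollapsing Sequences of Manifolds'', Geom. Funct. Anal. 12, p. 121-137 (2002)

\bibitem{KPT} V. Kapovitch, A. Petrunin and W. Tuschmann, ``Nilpotency, Almost Nonnegative Curvature, and the Gradient Flow on Alexandrov Spaces'', Ann. Math. 171, p. 343-373 (2010)

\bibitem{Li} P. Li, ``On the Sobolev Constant and the $p$-Spectrum of a Compact Riemannian Manifold'', Ann. Sci. \'Ecole Norm. Sup. 13, p. 451-468 (1980)

\bibitem{LY} P. Li and S.-T. Yau, ``On the Parabolic Kernel of the Schr\"odinger Operator'', Acta Math. 156, p. 153-201 (1986)

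\bibitem{Lott} J. Lott, ``$\widehat A$-Genus and Collapsing'', J. Geom. Anal. 10, p. 529-543 (2000)

\bibitem{PWW} X. Peng, B. Wang and Z. Wang, ``Structure of Torus Fibration Under the First Betti Number Restriction'', preprint, arXiv:2605.11552 (2026)

\bibitem{Perelman} G. Perelman, ``Elements of Morse Theory on Aleksandrov Spaces'', St. Petersburg Math. J. 5, p. 205-213 (1994)

\bibitem{SY} J.-P. Sha and D.-G. Yang, ``Positive Ricci Curvature on the Connected Sums of $S^n\times S^m$'', J. Diff. Geom. 33, p. 127-137 (1991)

\bibitem{ShY} T. Shioya and T. Yamaguchi, ``Collapsing Three-Manifolds under a Lower Curvature Bound'', J. Diff. Geom. 56, p. 1-66 (2000)

\bibitem{Wu} H. Wu, ``Manifolds of Partially Positive Curvature'', Indiana Univ. Math. J. 36, p. 525-548 (1987)

\bibitem{Y91} T. Yamaguchi, ``Collapsing and Pinching under a Lower Curvature Bound'', Ann. Math. 133, p. 317-357 (1991)

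\bibitem{Y96} T. Yamaguchi, ``A Convergence Theorem in the Geometry of Alexandrov Spaces'', S\'emin. Congr. 1, Soc. Math. France, p. 601-642 (1996)

\bibitem{Y12} T. Yamaguchi, ``Collapsing 4-Manifolds under a Lower Curvature Bound'', preprint, arXiv:1205.0323 (2012)

\end{thebibliography}
\end{document}
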